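\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Deformed Commutation Relations and Poisson Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q=(q_{ij})$ be a Hermitian matrix with $|q_{ij}|\le1$ and $|q_{ii}|<1$, and let $\cE_Q$ be the universal $C^*$-algebra for the relations $a_i^*a_j=\delta_{ij}I+q_{ij}a_ja_i^*$. We prove that the Fock representation of $\cE_Q$ is faithful, and that $\cE_Q$ is nuclear and has the $K$-theory of $\mathbb{C}$. When the pairs with $|q_{ij}|<1$ form a finite connected graph with at least two vertices, one explicit integer is a complete isomorphism invariant. For a countably infinite connected graph, the algebra is $\cO_\infty$. In particular, the universal algebra of the $q$-commutation relations is the Cuntz--Toeplitz algebra for every $q\in(-1,1)$, which settles the stability problem left by J{\o}rgensen, Schmitt and Werner. The main tool is a truncated form of the Poisson kernel that Muhly and Solel attached to shifts with operator-valued weights.
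\end{abstract}

\maketitle

\section{Introduction}

This paper takes its method from \cite{MS}, where Muhly and Solel study creation operators on a Fock space that carries operator-valued weights. Following M\"uller \cite{Mu} and Popescu \cite{Po}, they use the weights to attach a completely positive map to each representation, and they regard this map as a potential. Inverting the potential produces a defect operator, and with it a Poisson kernel that compares the representation with the weighted shifts. We apply this scheme to the relations
\begin{equation}\label{eq:ccr}
a_i^*a_j=\delta_{ij}I+q_{ij}a_ja_i^*,\qquad q_{ji}=\overline{q_{ij}},\quad |q_{ij}|\le1,\quad |q_{ii}|<1,
\end{equation}
whose Fock representation was constructed by Bo\.zejko and Speicher \cite{BS}.

When all the $q_{ij}$ vanish, the universal $C^*$-algebra $\cE_Q$ of \eqref{eq:ccr} is the Cuntz--Toeplitz algebra. J{\o}rgensen, Schmitt and Werner \cite{JSW} showed that this persists, and that the Fock representation remains faithful, as long as $|q_{ij}|<\sqrt2-1$. Their work left two questions. Is the Fock representation always faithful? Is the algebra independent of the parameters of modulus less than one? For constant $q_{ij}=q$ and finitely many generators, the \emph{image} of the Fock representation is now understood. After work of Dykema and Nica \cite{DN} and of Kennedy and Nica \cite{KN}, Kuzmin \cite{Ku} proved that it is the Cuntz--Toeplitz algebra for all $|q|<1$, leaving faithfulness open. Kuzmin and Pochekai \cite{KP} obtained faithfulness when $q_{ii}=0$ and all $|q_{ij}|<1$. At the other extreme, Proskurin \cite{Pr} treated the case in which every off-diagonal entry is unimodular. Matrices of zeros and ones give the Toeplitz algebras of right-angled Artin monoids, which were analyzed by Crisp and Laca \cite{CL} and classified by Eilers, Li and Ruiz \cite{ELR}.

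We answer the first question affirmatively for all the relations \eqref{eq:ccr} (Theorem \ref{thm:faithful}), and we show that $\cE_Q$ is nuclear and compute its $K$-theory (Theorem \ref{thm:K}). We answer the second, and classify the algebras completely, whenever the pairs with $|q_{ij}|<1$ form a connected graph (Theorems \ref{thm:class} and \ref{thm:infinite}). This covers the $q$-commutation relations for every $q\in(-1,1)$, with finitely or countably many generators. It also covers matrices in which unimodular and non-unimodular entries are mixed.

Two changes to the scheme of \cite{MS} are needed. There, the inverse of the potential is prescribed by a sequence of positive operators, and the weights are computed from it. Here the weights are given, and the corresponding sequence is not positive. What saves us is that it decays faster than any exponential. Secondly, the usual Poisson kernel sees only the Fock part of a representation. We therefore stop it at a finite box of degrees and put a different defect operator on each face of the box. The kernels so obtained are invertible, and they intertwine the generators and their adjoints up to exponentially small errors. From that point on, our route through the gauge action to classification theory follows the outline of \cite{Ku}.

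\section{Preliminaries}

Until Theorem \ref{thm:infinite}, the index set is $V=\{1,\dots,d\}$. Inner products are linear in the second variable, and $\N$ contains $0$. We order $\Z^d$ coordinatewise, write $\epsilon_i$ for its basis vectors, and put $\one=\sum_i\epsilon_i$. For $\alpha\in\N^d$, let $|\alpha|=\sum_i\alpha_i$. For $J\subseteq V$, let $\N^J$ be the set of $\alpha\in\N^d$ with $\supp\alpha\subseteq J$. The letter $C$ denotes constants that depend only on $Q$.

Fix $\theta\in(0,1)$ with $|q_{ii}|\le\theta$ for all $i$. For $\alpha,\beta\in\N^d$, set $q(\alpha,\beta)=\prod_{i,j}q_{ij}^{\alpha_i\beta_j}$, where $0^0=1$. Then $q(\beta,\alpha)=\overline{q(\alpha,\beta)}$, and
\begin{equation}\label{eq:decay}
|q(\alpha,\epsilon_i)|\le\theta^{\alpha_i},\qquad |q(\alpha,\alpha)|\le\theta^{|\alpha|^2/d}.
\end{equation}

Bounded solutions of \eqref{eq:ccr} satisfy $\|a_i\|^2\le(1-\theta)^{-1}$, so the universal unital $C^*$-algebra $\cE=\cE_Q$ exists. The torus $\mathbb{T}^d$ acts on it by the \emph{gauge action} $a_i\mapsto z_ia_i$. We give $a_i$ degree $\epsilon_i$ and $a_i^*$ degree $-\epsilon_i$. The spectral subspace $\cE(\beta)$, $\beta\in\Z^d$, is then the closed span of the $*$-monomials of degree $\beta$.

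Grade the free algebra $\mathbb{C}\langle x_1,\dots,x_d\rangle$ by $\deg x_i=\epsilon_i$, and define linear maps $\partial_i$ on it by
\[
\partial_i1=0,\qquad \partial_i(x_jf)=\delta_{ij}f+q_{ij}x_j\partial_if.
\]
For a word $u=x_{i_1}\cdots x_{i_m}$, put $\partial_u=\partial_{i_m}\cdots\partial_{i_1}$, and let $\langle u,g\rangle$ be the constant term of $\partial_ug$. This defines a sesquilinear form. The first assertion of the next theorem is from \cite{BS} and the second is from \cite{JPS}.

\begin{thm}\label{thm:fock}
The form is positive semidefinite. Its null space is the two-sided ideal generated by the elements $x_jx_i-q_{ij}x_ix_j$ with $|q_{ij}|=1$.
\end{thm}

The Hausdorff completion is the \emph{Fock space} $\cF=\bigoplus_{\alpha\in\N^d}\cF_\alpha$. We set $\cF_\alpha=0$ for $\alpha\notin\N^d$, and we use the same letter for a polynomial and its class. Let $\lambda_i$ and $\rho_i$ be left and right multiplication by $x_i$. Then $\lambda_i^*=\partial_i$, and the $\lambda_i$ satisfy \eqref{eq:ccr}. Induction on $|\alpha|$ shows that they are bounded. The \emph{Fock representation} $\lambda$ of $\cE$ sends $a_i$ to $\lambda_i$.

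\begin{defn}
The \emph{graph of $Q$} has vertex set $V$, and distinct vertices $i,j$ are adjacent when $|q_{ij}|<1$. For $J\subseteq V$, put
\[
\mu_J(t)=\sum_{S}(-1)^{|S|}\prod_{j\in S}t_j,
\]
where $S$ runs over the subsets of $J$, including $\emptyset$, that contain no adjacent pair. We write $\chi(Q)=\mu_V(1,\dots,1)$.
\end{defn}

Let $\cM$ be the monoid generated by the $x_i$ subject to $x_ix_j=x_jx_i$ for $|q_{ij}|=1$. Divide each word by one factor $q_{ij}$ for every occurrence of an $x_j$ to the left of an $x_i$ with $j>i$ and $|q_{ij}|=1$. This rescaling turns the relations in Theorem \ref{thm:fock} into those of $\cM$. Hence $\cF_\alpha$ has a linear basis indexed by the elements of $\cM$ of degree $\alpha$, and multiplication agrees with that of $\cM$ up to unimodular scalars.

\begin{lem}\label{lem:factor}
Let $n\in(\N\cup\{\infty\})^d$. Each $w\in\cM$ has exactly one factorization $w=uv$ such that $\deg u\le n$ and $v\notin x_j\cM$ for every $j$ with $(\deg u)_j<n_j$.
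\end{lem}

\begin{proof}
Write $w=x_{i_1}\cdots x_{i_m}$. Order the positions by the transitive closure of the relation ``$r<s$ and $|q_{i_ri_s}|<1$''. The words that represent $w$ are the linear extensions of this order, so the factorizations of $w$ correspond to its lower sets. The occurrences of any one letter form a chain. Thus the lower sets of degree at most $n$ are closed under unions, and exactly one of them is maximal. The condition on $v$ expresses maximality.
\end{proof}

By the formula of Cartier and Foata \cite{CF}, the elements of $\cM$ with degree in $\N^J$ have generating function $1/\mu_J(t)$. Taking $n_j=\infty$ on $J$ and $n_j=0$ off $J$ in the lemma, we obtain
\begin{equation}\label{eq:count}
\sum_{v\in\cM\setminus\bigcup_{j\in J}x_j\cM}t^{\deg v}=\frac{\mu_J(t)}{\mu_V(t)}.
\end{equation}

\section{The Setting}

We represent $\cE$ faithfully on a Hilbert space $H$ and write $a(f)=f(a_1,\dots,a_d)$. The first task is to compare the operators $a(f)$ with the Fock norms of the polynomials $f$.

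Given a word $u=x_{i_1}\cdots x_{i_m}$ and $S\subseteq\{1,\dots,m\}$, let $u_S$ be the subword in the positions $S$, and put
\[
c_S(u)=\prod_{r<s,\ r\notin S,\ s\in S}q_{i_si_r}.
\]
The following lemma is a form of Wick's theorem.

\begin{lem}\label{lem:wick}
If $u$ is a word and $g$ is homogeneous of degree $\sigma$, then
\begin{equation}\label{eq:wick}
a(u)^*a(g)=\sum_{S}\overline{c_S(u)}\,q(\deg u_{S^c},\sigma-\deg u_S)\,a(\partial_{u_S}g)\,a(u_{S^c})^*,
\end{equation}
where the sum is over those $S$ with $\deg u_S\le\sigma$.
\end{lem}

\begin{proof}
Repeated use of \eqref{eq:ccr} gives
\begin{equation}\label{eq:onestep}
a_i^*a(g)=a(\partial_ig)+q(\epsilon_i,\sigma)a(g)a_i^*.
\end{equation}
To pass from $u$ to $ux_i$, multiply \eqref{eq:wick} on the left by $a_i^*$ and apply \eqref{eq:onestep} to $\partial_{u_S}g$. The second term of \eqref{eq:onestep} gives the summand for $ux_i$ indexed by $S$. The first gives the one indexed by $S\cup\{m+1\}$, because
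\[
\overline{c_{S\cup\{m+1\}}(ux_i)}=\overline{c_S(u)}\,q(\deg u_{S^c},\epsilon_i).\qedhere
\]
\end{proof}

Suppose $|q_{ij}|=1$, and let $f=x_jx_i-q_{ij}x_ix_j$. Every $\partial_k$ kills $f$, so \eqref{eq:wick} gives $a(f)^*a(f)=q_{ii}q_{jj}a(f)a(f)^*$. Taking norms, we recover the known fact that
\begin{equation}\label{eq:commute}
a_ja_i=q_{ij}a_ia_j\qquad\text{whenever }|q_{ij}|=1.
\end{equation}
By Theorem \ref{thm:fock}, then, $a(f)$ depends only on the class of $f$ in $\cF$, and the following maps are well defined.

\begin{defn}
Let $A_\alpha:\cF_\alpha\otimes H\to H$ and $M_{\beta,\gamma}:\cF_\beta\otimes\cF_\gamma\to\cF_{\beta+\gamma}$ be given by $A_\alpha(f\otimes h)=a(f)h$ and $M_{\beta,\gamma}(f\otimes g)=fg$. The \emph{potential} is the formal sum of the completely positive maps
\[
\Theta_\alpha(b)=A_\alpha(I\otimes b)A_\alpha^*,\qquad b\in\cE,\ \alpha\in\N^d.
\]
\end{defn}

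The definitions, together with the adjoint of \eqref{eq:onestep}, give
\begin{align}
(I\otimes A_\gamma^*)A_\beta^*&=(M_{\beta,\gamma}^*\otimes I)A_{\beta+\gamma}^*,\label{eq:AM}\\
(I\otimes a_i^*)A_\alpha^*&=(\rho_i^*\otimes I)A_{\alpha+\epsilon_i}^*,\label{eq:right}\\
A_\alpha^*a_i^*&=(\lambda_i^*\otimes I)A_{\alpha+\epsilon_i}^*,\label{eq:ann}\\
A_\alpha^*a_i&=(\lambda_i\otimes I)A_{\alpha-\epsilon_i}^*+q(\alpha,\epsilon_i)(I\otimes a_i)A_\alpha^*.\label{eq:cre}
\end{align}
Also, if we compute $\langle u,gg'\rangle=\langle1,\lambda(a(u)^*a(g))g'\rangle$ by \eqref{eq:wick}, only the terms with $\deg u_S=\deg g$ survive. Hence, for words $u$ of degree $\beta+\gamma$,
\begin{equation}\label{eq:Mstar}
M_{\beta,\gamma}^*u=\sum_{\deg u_S=\beta}c_S(u)\,u_S\otimes u_{S^c}.
\end{equation}

\begin{rem}\label{rem:l1}
Suppose that a self-adjoint operator on $\cF_\alpha$ is induced by a linear map $L$ on the span of the words of degree $\alpha$ in the free algebra. Its eigenvalues are eigenvalues of $L$. Its norm is therefore at most the operator norm of $L$ for the $\ell^1$ norm on coefficients.
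\end{rem}

For constant $q$, the first bound below is a well-known inequality of Bo\.zejko \cite{Bo}.

\begin{prop}\label{prop:bounds}
The norms $\|M_{\beta,\gamma}\|$ and $\|A_\alpha\|$ are bounded independently of $\alpha,\beta,\gamma$.
\end{prop}

\begin{proof}
In $|c_S(u)|$, keep only the factors that come from two equal letters. This bounds $\sum_{\deg u_S=\beta}|c_S(u)|$ by a product of $d$ Gaussian binomial coefficients with base $\theta$, and so by $C_0=\prod_{k\ge1}(1-\theta^k)^{-d}$. Remark \ref{rem:l1}, applied to $M_{\beta,\gamma}M_{\beta,\gamma}^*$, gives $\|M_{\beta,\gamma}\|^2\le C_0$.

For $f,g\in\cF_\alpha$, write $M_{\beta,\gamma}^*f=\sum f'\otimes f''$ and $M_{\beta,\gamma}^*g=\sum g'\otimes g''$. Since $\partial_u$ is the adjoint of left multiplication by $u$, equations \eqref{eq:wick} and \eqref{eq:Mstar} say that
\[
\langle a(f)h,a(g)k\rangle=\sum_{\beta+\gamma=\alpha}q(\gamma,\gamma)\sum\langle f',g'\rangle\,\langle a(g'')^*h,a(f'')^*k\rangle.
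\]
Equivalently, for $\zeta\in\cF_\alpha\otimes H$,
\[
\|A_\alpha\zeta\|^2=\sum_{\beta+\gamma=\alpha}q(\gamma,\gamma)\langle\eta_\gamma,\Sigma\eta_\gamma\rangle,\qquad \eta_\gamma=(I\otimes I\otimes A_\gamma^*)(M_{\beta,\gamma}^*\otimes I)\zeta,
\]
where $\Sigma$ exchanges the two middle factors of $\cF_\beta\otimes\cF_\gamma\otimes\cF_\gamma\otimes H$. By \eqref{eq:decay},
\[
\|A_\alpha\|^2\le C_0\sum_{\gamma\le\alpha}\theta^{|\gamma|^2/d}\|A_\gamma\|^2.
\]
Choose $N$ with $C_0\sum_{|\gamma|>N}\theta^{|\gamma|^2/d}\le\frac12$. The finite numbers $b_m=\max_{|\alpha|\le m}\|A_\alpha\|^2$ then satisfy $b_m\le Cb_N+\frac12b_m$, so they are bounded.
\end{proof}

\section{Inverting the Potential}

In this section we invert the potential as a formal series and show that the inverse converges very rapidly.

\begin{defn}
The self-adjoint operators $D_\alpha$ on $\cF_\alpha$ are defined recursively by $D_0=I$ and
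\begin{equation}\label{eq:renewal}
\sum_{\beta+\gamma=\alpha}M_{\beta,\gamma}(I\otimes D_\gamma)M_{\beta,\gamma}^*=0,\qquad\alpha\ne0.
\end{equation}
We put $\Delta_\gamma=A_\gamma(D_\gamma\otimes I)A_\gamma^*\in\cE(0)$.
\end{defn}

By \eqref{eq:AM} and \eqref{eq:renewal},
\begin{equation}\label{eq:inverse}
\sum_{\beta+\gamma=\alpha}\Theta_\beta(\Delta_\gamma)=\delta_{\alpha,0}I.
\end{equation}

Let $E_\alpha$ be the Hilbert space in which the words of degree $\alpha$ form an orthonormal basis. Let $R_\alpha:\cF_\alpha\to E_\alpha$ be the right inverse of the quotient map that selects the preimage of least norm.

\begin{rem}
If all $|q_{ij}|<1$, the $\lambda_i$ are weighted shifts in the sense of \cite{MS}, and the operators $R_\alpha R_\alpha^*$ are the blocks of the operators called $R_k^2$ there. Equation \eqref{eq:renewal} is then the recursion of \cite[Section 4]{MS} for the operators $X_\alpha=-R_\alpha D_\alpha R_\alpha^*$. The next lemma shows that these are not positive in general.
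\end{rem}

The formula for $D_\alpha$ is the familiar one for the antipode of a braided tensor algebra. The idea of playing its Gaussian decay against cruder bounds on the weights has a precedent in the work of Miyagawa and Speicher \cite{MiS}.

\begin{lem}\label{lem:D}
If $u=x_{i_1}\cdots x_{i_m}$ has degree $\alpha$, then
\[
D_\alpha u=(-1)^m\Big(\prod_{r<s}q_{i_si_r}\Big)x_{i_m}\cdots x_{i_1}.
\]
Moreover, $\|D_\alpha\|\le\theta^{\sum_i\alpha_i(\alpha_i-1)/2}$, and for every $c>0$,
\begin{equation}\label{eq:summable}
\sum_\alpha c^{|\alpha|}\|D_\alpha\|\,\|R_\alpha\|^2<\infty.
\end{equation}
\end{lem}

\begin{proof}
Call the proposed expression $D'u$. For $m\ge1$, the sum $\sum_Sc_S(u)\,u_S\,D'(u_{S^c})$ vanishes, since the terms indexed by $S$ and by $S\cup\{m\}$ cancel whenever $m\notin S$. Comparison with \eqref{eq:Mstar} and \eqref{eq:renewal} proves the formula by induction on $m$. The bound on $\|D_\alpha\|$ now follows from Remark \ref{rem:l1}.

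Let $m=|\alpha|>d$. Some $\alpha_i$ is at least $2$, so $\|D_\alpha\|\le\theta$. By \eqref{eq:renewal}, every $f\in\cF_\alpha$ satisfies
\[
f=-\sum_{\substack{\beta+\gamma=\alpha\\ \beta,\gamma\ne0}}M_{\beta,\gamma}(I\otimes D_\gamma)M_{\beta,\gamma}^*(I+D_\alpha)^{-1}f.
\]
Concatenation embeds $E_\beta\otimes E_\gamma$ isometrically in $E_\alpha$. Replacing the leftmost $M_{\beta,\gamma}$ by $R_\beta\otimes R_\gamma$ therefore produces a preimage of $f$, and
\[
\|R_\alpha\|\le C(m+1)^d\max\{\|R_\beta\|\,\|R_\gamma\|:\beta+\gamma=\alpha,\ \beta,\gamma\ne0\}.
\]
We have $\|R_{\epsilon_i}\|=1$. After enlarging $C$ to cover $2\le m\le d$, induction gives $\|R_\alpha\|\le(C(m+1)^d)^{m-1}$ for all $m\ge1$. Since $\|D_\alpha\|\le\theta^{(m^2/d-m)/2}$, the series \eqref{eq:summable} converges.
\end{proof}

We can now identify the defect operators. There is one for each set of generators.

\begin{prop}\label{prop:defect}
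For $J\subseteq V$, the series $p_J=\sum_{\gamma\in\N^J}\Delta_\gamma$ converges absolutely in $\cE(0)$. In every representation, $p_J$ is the projection onto $\bigcap_{j\in J}\ker a_j^*$. In particular, $p_\emptyset=I$.
\end{prop}

\begin{proof}
Convergence follows from Proposition \ref{prop:bounds} and Lemma \ref{lem:D}. Fix $j\in J$. The formula for $D_\alpha$ shows that $D_{\gamma+\epsilon_j}\lambda_j=-q(\gamma,\epsilon_j)\rho_jD_\gamma$ on $\cF_\gamma$. Put
\[
Y_\gamma=A_{\gamma+\epsilon_j}(D_{\gamma+\epsilon_j}\lambda_j\otimes I)A_\gamma^*,
\]
with $Y_\gamma=0$ for $\gamma\notin\N^d$. Equations \eqref{eq:cre} and \eqref{eq:right} give $\Delta_\gamma a_j=Y_{\gamma-\epsilon_j}-Y_\gamma$. The $Y_\gamma$ are absolutely summable, so $p_Ja_j=0$. Thus the self-adjoint operator $p_J$ has its range in $\bigcap_{j\in J}\ker a_j^*$. It is the identity on that subspace, because $A_\gamma^*$ vanishes there for every nonzero $\gamma\in\N^J$.
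\end{proof}

\section{Representations and Truncated Poisson Kernels}

The purpose of this section is to establish the following theorem.

\begin{thm}\label{thm:faithful}
The Fock representation of $\cE_Q$ is faithful.
\end{thm}

In our notation, the Poisson kernel of \cite[Section 5]{MS} is $\bigoplus_\alpha(I\otimes p_V)A_\alpha^*$. It vanishes in any representation that kills $p_V$, so we modify it.

\begin{defn}
For $n\in\N^d$, the \emph{truncated Poisson kernel} $K_n:H\to\cF\otimes H$ is given by
\[
K_nh=\bigoplus_{0\le\alpha\le n}\big(I\otimes p_{\supp(n-\alpha)}\big)A_\alpha^*h.
\]
We write $G_n=K_n^*K_n=\sum_{0\le\alpha\le n}\Theta_\alpha(p_{\supp(n-\alpha)})\in\cE(0)$.
\end{defn}

\begin{lem}\label{lem:intertwine}
For all $n$ and $i$, we have $K_na_i^*=(\lambda_i^*\otimes I)K_{n+\epsilon_i}$ and
\[
\|K_{n+\epsilon_i}a_i-(\lambda_i\otimes I)K_n\|\le C(|n|+1)^d\theta^{n_i}.
\]
\end{lem}

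\begin{proof}
The equation follows from \eqref{eq:ann}. By \eqref{eq:cre}, the difference to be estimated has components
\[
q(\alpha,\epsilon_i)\big(I\otimes p_{\supp(n+\epsilon_i-\alpha)}a_i\big)A_\alpha^*,\qquad 0\le\alpha\le n+\epsilon_i.
\]
If $\alpha_i\le n_i$, the component is zero by Proposition \ref{prop:defect}. If $\alpha_i=n_i+1$, its norm is at most $C\theta^{n_i}$ by \eqref{eq:decay} and Proposition \ref{prop:bounds}.
\end{proof}

The next estimate is the central one. Its losses are only polynomial, so they will be outweighed by the factor $\theta^{n_i}$.

\begin{lem}\label{lem:lower}
For all $n\in\N^d$,
\[
C^{-1}(|n|+1)^{-d^2}I\le G_n\le C(|n|+1)^dI.
\]
\end{lem}

\begin{proof}
The upper bound follows from Proposition \ref{prop:bounds}. For the lower bound, we prove by induction on the cardinality of $J=\supp n$ that
\begin{equation}\label{eq:ind}
\|h\|^2\le C(|n|+1)^{d|J|}\|K_nh\|^2,\qquad h\in H.
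\end{equation}
This is clear for $J=\emptyset$, since $G_0=I$. For $J\ne\emptyset$, let
\[
\Omega=\{\alpha\in\N^J:\alpha_j<n_j\text{ for all }j\in J\},\qquad \Omega'=\{\alpha:0\le\alpha\le n\}\setminus\Omega,
\]
and put $\nu(h)=\max_{\alpha\in\Omega'}\|A_\alpha^*h\|^2$. Summing \eqref{eq:inverse} over $\alpha\in\Omega$ gives
\begin{equation}\label{eq:box}
I=\sum_{\beta\in\Omega}\Theta_\beta(p_J)-\sum_{\beta\in\Omega}\ \sum_{\substack{\gamma\in\N^J\\ \beta+\gamma\notin\Omega}}\Theta_\beta(\Delta_\gamma).
\end{equation}
The first sum is at most $G_n$.

Consider a term of the double sum. The operator $A_\gamma$ is the composition of $R_\gamma\otimes I$ with the row $(a(w))_w$, where $w$ runs over the words of degree $\gamma$. Hence
\[
|\langle h,\Theta_\beta(\Delta_\gamma)h\rangle|\le\|D_\gamma\|\,\|R_\gamma\|^2\sum_w\|(I\otimes a(w)^*)A_\beta^*h\|^2.
\]
Write $w=w'w''$, where $w'$ is the shortest initial segment with $\beta+\deg w'\notin\Omega$. Then $\beta+\deg w'\in\Omega'$. We have $a(w)^*=a(w'')^*a(w')^*$, and the $\rho_i$ are bounded by Proposition \ref{prop:bounds}. Applying \eqref{eq:right} to the letters of $w'$, we see that each summand is at most $C^{|\gamma|}\nu(h)$. There are at most $d^{|\gamma|}$ summands, so \eqref{eq:box} and \eqref{eq:summable} yield
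\begin{equation}\label{eq:reduce}
\|h\|^2\le\|K_nh\|^2+C(|n|+1)^d\nu(h).
\end{equation}

Finally, let $\alpha\in\Omega'$. The support of $n-\alpha$ is a proper subset of $J$, so the induction hypothesis gives
\[
\|A_\alpha^*h\|^2\le C(|n|+1)^{d(|J|-1)}\|(I\otimes K_{n-\alpha})A_\alpha^*h\|^2.
\]
By \eqref{eq:AM}, the component of $(I\otimes K_{n-\alpha})A_\alpha^*h$ indexed by $\gamma$ is $M_{\alpha,\gamma}^*\otimes I$ applied to the component of $K_nh$ indexed by $\alpha+\gamma$. Thus $\|(I\otimes K_{n-\alpha})A_\alpha^*h\|\le C\|K_nh\|$. Substitution in \eqref{eq:reduce} proves \eqref{eq:ind}.
\end{proof}

We may therefore form the isometries $U_n=K_nG_n^{-1/2}$.

\begin{prop}\label{prop:limit}
Let $\beta,\beta'\in\Z^d$ and $x\in\cE(\beta-\beta')$. If $n=m\one$ and $m\to\infty$, then
\[
\|x-U_{n+\beta}^*(\lambda(x)\otimes I)U_{n+\beta'}\|\to0.
\]
\end{prop}

\begin{proof}
It is enough to treat a $*$-monomial $x$. Write $K,G$ for $K_{n+\beta},G_{n+\beta}$, and $K',G'$ for $K_{n+\beta'},G_{n+\beta'}$. Let $\approx$ mean equality up to an error of norm $O(m^k\theta^m)$ for some $k$. Lemma \ref{lem:intertwine}, applied one letter at a time, gives
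\[
Kx\approx(\lambda(x)\otimes I)K',\qquad K'x^*\approx(\lambda(x)^*\otimes I)K.
\]
Hence $Gx\approx K^*(\lambda(x)\otimes I)K'\approx xG'$. If $G,G'\ge gI$ with $g>0$, the formula $G^{-1/2}=\pi^{-1}\int_0^\infty(G+s)^{-1}s^{-1/2}\,ds$ and the resolvent identity show that
\[
\|G^{-1/2}x-xG'^{-1/2}\|\le\tfrac12g^{-3/2}\|Gx-xG'\|.
\]
By Lemma \ref{lem:lower}, then, $G^{-1/2}x\approx xG'^{-1/2}$. It follows that $U_{n+\beta}x\approx(\lambda(x)\otimes I)U_{n+\beta'}$, and we multiply on the left by $U_{n+\beta}^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful}]
Proposition \ref{prop:limit} shows that $\lambda$ is isometric on $\cE(0)$. The grading of $\cF$ implements the gauge action, so $\ker\lambda$ is gauge invariant. If $\lambda(x)=0$, the average of $x^*x$ over $\mathbb{T}^d$ lies in $\cE(0)\cap\ker\lambda=\{0\}$. Thus $x=0$.
\end{proof}

For the finer structure of $\cE$, we also need to know the range of $U_n$.

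\begin{lem}\label{lem:unitary}
Choose an orthonormal basis in each $\cF_\alpha$. For a basis vector $f$ with $\deg f\le n$, put
\[
v_{n,f}=G_n^{-1/2}a(f)\,p_{\supp(n-\deg f)}\in\cE(\deg f).
\]
Then $\sum_fv_{n,f}v_{n,f}^*=I$ and $v_{n,f}^*v_{n,g}=\delta_{f,g}\,p_{\supp(n-\deg f)}$.
\end{lem}

\begin{proof}
We have $U_nh=\sum_ff\otimes v_{n,f}^*h$, so the first equation says that $U_n$ is an isometry. The second says that its range is all of $\bigoplus_{\alpha\le n}\cF_\alpha\otimes p_{\supp(n-\alpha)}H$. By Theorem \ref{thm:faithful}, we may check this with $H=\cF$. In that case $U_n$ maps $\cF_\sigma$ isometrically into
\[
\bigoplus_{\alpha\le n}\cF_\alpha\otimes p_{\supp(n-\alpha)}\cF_{\sigma-\alpha}.
\]
Now $p_J\cF_\gamma$ is the orthogonal complement of $\sum_{j\in J}x_j\cF_{\gamma-\epsilon_j}$ in $\cF_\gamma$. Its dimension is the number of elements of degree $\gamma$ in $\cM\setminus\bigcup_{j\in J}x_j\cM$. By Lemma \ref{lem:factor}, the displayed space has the same finite dimension as $\cF_\sigma$.
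\end{proof}

\section{The Gauge Action and $K$-Theory}

From now on we identify $\cE$ with $\lambda(\cE)$. Then $p_V$ is the rank one projection onto the cyclic vector $1\in\cF$, so $\cE$ contains the compact operators $\cK$. In this section we prove the next theorem.

\begin{thm}\label{thm:K}
The algebra $\cE_Q$ is nuclear and satisfies the universal coefficient theorem (UCT). The group $K_0(\cE_Q)$ is infinite cyclic with generator $[I]$, the group $K_1(\cE_Q)$ is zero, and $[p_V]=\chi(Q)[I]$.
\end{thm}

We use the standard picture of the crossed product by the gauge action,
\[
\cB=\overline{\operatorname{span}}\{x\otimes e_{\beta,\beta'}:x\in\cE(\beta-\beta')\}\subseteq\cE\otimes\cK(\ell^2(\Z^d)),
\]
where the $e_{\beta,\beta'}$ are the matrix units. The dual action of $\Z^d$ is $\tau_\gamma(x\otimes e_{\beta,\beta'})=x\otimes e_{\beta-\gamma,\beta'-\gamma}$. Takai duality identifies $\cB\rtimes_\tau\Z^d$ with $\cE\otimes\cK(\ell^2(\Z^d))$, compatibly with the inclusion of $\cB$. We make $K_0(\cB)$ a module over $\Lambda=\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$ by letting $t^\gamma$ act through $\tau_\gamma$. For a projection $p\in\cE(0)$, we write $\langle p\rangle$ for the class of $p\otimes e_{0,0}$. General facts about AF algebras and $K$-theory may be found in \cite{Bl}.

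\begin{prop}\label{prop:AF}
The algebra $\cB$ is AF. The module $K_0(\cB)$ is free on $\langle I\rangle$, and $\langle p_J\rangle=\mu_J\langle I\rangle$. The positive cone is generated, as a monoid, by the classes $t^\gamma\langle p_J\rangle$ with $\gamma\in\Z^d$ and $J\subseteq V$.
\end{prop}

\begin{proof}
Fix a finite set $F\subseteq\Z^d$, and let $n=m\one$ with $m$ large. For $\beta\in F$ and a basis vector $f$ with $\deg f\le n+\beta$, put
\[
y_{\beta,f}=v_{n+\beta,f}\otimes e_{\beta,\beta-\deg f}\in\cB.
\]
By Lemma \ref{lem:unitary}, these are partial isometries with mutually orthogonal ranges. The initial projection of $y_{\beta,f}$ is $p_{\supp(n+\kappa)}\otimes e_{\kappa,\kappa}$, where $\kappa=\beta-\deg f$. Any two of these initial projections are equal or orthogonal. So the products $y_{\beta,f}y_{\beta',g}^*$ span a finite dimensional $C^*$-algebra $\cB_{F,m}$, whose minimal projections have classes of the form $t^\gamma\langle p_J\rangle$.

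If $\beta,\beta'\in F$ and $x\in\cE(\beta-\beta')$, then $\langle f,xg\rangle=0$ unless $\beta-\deg f=\beta'-\deg g$. Therefore
\[
\big(U_{n+\beta}^*(x\otimes I)U_{n+\beta'}\big)\otimes e_{\beta,\beta'}=\sum_{f,g}\langle f,xg\rangle\,y_{\beta,f}y_{\beta',g}^*\in\cB_{F,m}.
\]
By Proposition \ref{prop:limit}, each finite subset of $\cB$ lies arbitrarily close to some $\cB_{F,m}$. Thus $\cB$ is AF, by Bratteli's local criterion. Moreover, each projection over $\cB$ is equivalent to one over some $\cB_{F,m}$, which proves the assertion about the cone.

Apply Lemma \ref{lem:unitary} with $n=\sum_{j\in J}\epsilon_j$. It gives
\[
\langle I\rangle=\langle p_J\rangle+\sum_{0\ne\alpha\le n}(\dim\cF_\alpha)\,t^\alpha\langle p_{J\setminus\supp\alpha}\rangle.
\]
By induction on $|J|$, every $\langle p_J\rangle$ lies in $\Lambda\langle I\rangle$. Hence $K_0(\cB)=\Lambda\langle I\rangle$.

For $\sigma\in\Z^d$, the algebra $\cB$ acts by compact operators on the subspace $\bigoplus_\kappa\cF_{\sigma+\kappa}\otimes\mathbb{C}e_\kappa$ of $\cF\otimes\ell^2(\Z^d)$. Taking ranks there defines a homomorphism $r_\sigma:K_0(\cB)\to\Z$. By \eqref{eq:count}, the additive map $\sum_\sigma r_\sigma(\cdot)t^\sigma$ sends $t^\gamma\langle p_J\rangle$ to the formal series $t^\gamma\mu_J/\mu_V$. In particular, it sends $\phi\langle I\rangle$ to $\phi/\mu_V$ for $\phi\in\Lambda$. This proves both that the module is free and that $\langle p_J\rangle=\mu_J\langle I\rangle$.
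\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Nuclearity and the UCT hold because $\cE$ is stably isomorphic to a crossed product of an AF algebra by $\Z^d$. The projections $I\otimes e_{\beta,\beta}$ span a $\tau$-invariant copy of $c_0(\Z^d)$ in $\cB$. By Proposition \ref{prop:AF}, its inclusion induces an isomorphism in $K$-theory. Applying the Pimsner--Voiculescu sequence and the five lemma $d$ times, we find that the same is true of the induced map between the crossed products by $\Z^d$. That map is $k\mapsto I\otimes k$, from $\cK(\ell^2(\Z^d))$ to $\cE\otimes\cK(\ell^2(\Z^d))$. This gives the groups. The natural map $K_0(\cB)\to K_0(\cE)$ sends $t^\gamma\langle I\rangle$ to $[I]$, so $[p_V]=\mu_V(1,\dots,1)[I]$.
\end{proof}

\section{Classification}

Let $Q^\circ$ be the matrix whose entries are $1$ where $|q_{ij}|=1$ and $0$ elsewhere. It has the same graph as $Q$, and $\cE_{Q^\circ}$ is the Toeplitz algebra of the right-angled Artin monoid $\cM$ \cite{CL}.

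\begin{thm}\label{thm:class}
Let $Q$ and $Q'$ be finite matrices as in \eqref{eq:ccr}, possibly of different sizes. Suppose that their graphs are connected and have at least two vertices. Then $\cE_Q/\cK$ is simple and purely infinite, and
\[
\cE_Q\cong\cE_{Q'}\quad\text{if and only if}\quad\chi(Q)=\chi(Q').
\]
In particular, $\cE_Q\cong\cE_{Q^\circ}$.
\end{thm}

The proof rests on two lemmas, in both of which $Q$ satisfies these hypotheses. We identify $K_0(\cB)$ with $\Lambda$.

\begin{lem}\label{lem:dominate}
If $J\ne V$, then $\mu_J\ge t^{\one}$ in $K_0(\cB)$. Consequently, $I$ is equivalent in $\cE$ to a subprojection of $p_J$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:AF}, the order on $\Lambda$ depends only on the graph. To prove the inequality we may therefore assume that $Q=Q^\circ$. List the vertices as $i_1,\dots,i_d$ so that $i_1\notin J$ and each later vertex is adjacent to an earlier one. Then $s=a_{i_1}\cdots a_{i_d}$ is an isometry. If $j\in J$, then $a_j^*s=0$, because $a_j^*$ commutes past the factors of $s$ until it meets one adjacent to $j$, and this happens before it reaches $a_j$. So $ss^*\le p_J$, and the partial isometry $s\otimes e_{0,-\one}$ gives the inequality. The last assertion follows for general $Q$, since $K_0$ determines the comparison of projections in the AF algebra $\cB$.
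\end{proof}

Put $\cO=\cE/\cK$ and $\overline{\cB}=\cO\rtimes\mathbb{T}^d$. The kernel of $\cB\to\overline{\cB}$ is $\cK\rtimes\mathbb{T}^d$. It is a direct sum of algebras of compact operators, whose minimal projections have the classes $t^\gamma\mu_V$. Thus $\overline{\cB}$ is AF, and $K_0(\overline{\cB})=\Lambda/\mu_V\Lambda$ with the quotient order. Proposition \ref{prop:AF} and Lemma \ref{lem:dominate} show that
\begin{equation}\label{eq:big}
\text{every nonzero projection $e\in\overline{\cB}$ satisfies $[e]\ge t^\gamma$ for some $\gamma$.}
\end{equation}

Recall that an automorphism $\psi$ is \emph{properly outer} if $\|\psi|_{\mathcal{I}}-\operatorname{Ad}u\|=2$ for every nonzero invariant ideal $\mathcal{I}$ and every unitary multiplier $u$ of $\mathcal{I}$.

\begin{lem}\label{lem:outer}
For $\beta\ne0$, the automorphism $\tau_\beta$ of $\overline{\cB}$ is properly outer.
\end{lem}

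\begin{proof}
Choose $i$ with $\beta_i\ne0$. For $0<\delta\le1$, let $w\in\mathbb{R}^d$ have $w_i=\delta$ and all other coordinates equal to $1$. Let $s$ be the least positive number at which one of the functions $\mu_J(sw)$ vanishes, and put $z=sw$. Since $\mu_{\{j\}}=1-t_j$ and $d\ge2$, this number exists and is at most $1$. Since every $\mu_J(0)$ equals $1$, it has a positive lower bound independent of $\delta$. So for small $\delta$,
\[
z^\beta=s^{\sum_j\beta_j}\,\delta^{\beta_i}\ne1.
\]
All the numbers $\mu_J(z)$ are nonnegative, so evaluation at $z$ is a positive homomorphism on $K_0(\cB)$. Lemma \ref{lem:dominate} gives $\mu_J(z)>0$ for $J\ne V$, and therefore $\mu_V(z)=0$. Hence evaluation at $z$ passes to $K_0(\overline{\cB})$. By \eqref{eq:big}, it is strictly positive on each nonzero projection $e$. It follows that $[\tau_\beta(e)]=t^\beta[e]\ne[e]$.

Suppose now that $\|\tau_\beta|_{\mathcal{I}}-\operatorname{Ad}u\|<2$. The same bound holds on the multiplier algebra of $\mathcal{I}$. Apply it to $2e-I$, where $e$ is a nonzero projection in the AF algebra $\mathcal{I}$. We get $\|\tau_\beta(e)-ueu^*\|<1$, and so $[\tau_\beta(e)]=[e]$, a contradiction.
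\end{proof}

We write $\precsim$ for Cuntz subequivalence. We shall use R{\o}rdam's lemma, that $(y-\varepsilon)_+\precsim x$ when $x,y\ge0$ and $\|x-y\|<\varepsilon$. We shall also use the fact that a unital $C^*$-algebra other than $\mathbb{C}$ is simple and purely infinite if $I\precsim x$ for all nonzero $x\ge0$; see \cite{Ro}.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Olesen and Pedersen \cite[Lemma 7.1]{OP} prove the following. Let $\psi_1,\dots,\psi_k$ be properly outer automorphisms of a separable $C^*$-algebra, let $b_0\ge0$ and $b_1,\dots,b_k$ be elements of it, and let $\varepsilon>0$. Then there is a positive element $c$ of norm one with $\|cb_0c\|>\|b_0\|-\varepsilon$ and $\|cb_l\psi_l(c)\|<\varepsilon$ for $1\le l\le k$.

Let $x$ be a nonzero positive element of $\overline{\cB}\rtimes\Z^d=\cO\otimes\cK(\ell^2(\Z^d))$, scaled so that its conditional expectation onto $\overline{\cB}$ has norm one. Approximate $x$ within $1/5$ by a positive finite sum $\sum_\beta b_\beta u_\beta$, where the $u_\beta$ implement $\tau$. By Lemma \ref{lem:outer} and the result just quoted, there is a positive $c\in\overline{\cB}$ with $\|cb_0c\|>3/5$ and $\|cxc-cb_0c\|<2/5$. So $0\ne(cb_0c-2/5)_+\precsim x$. As $\overline{\cB}$ is AF, it contains a nonzero projection $e\precsim x$, and \eqref{eq:big} gives $I\otimes e_{0,0}\precsim x$. Thus $I\precsim y$ for every nonzero positive $y\in\cO$.

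The algebra $\cO$ is nonzero, because $\cF$ is infinite dimensional. It is not $\mathbb{C}$, since the gauge action would then force the images of the $a_i$ to vanish, contrary to \eqref{eq:ccr}. Hence $\cO$ is simple and purely infinite. It is stably isomorphic to $\overline{\cB}\rtimes\Z^d$, so it is a Kirchberg algebra satisfying the UCT.

We now use the following case of the classification theorem of Gabe and Ruiz \cite{GR}. Two unital essential extensions of UCT Kirchberg algebras by $\cK$ have isomorphic middle algebras if there is an isomorphism of their six-term sequences that preserves the classes of the units and the order on $K_0(\cK)$. By Theorem \ref{thm:K}, the sequence for $\cE_Q$ is
\[
0\to K_1(\cO)\to\Z\xrightarrow{\ \chi(Q)\ }\Z\to K_0(\cO)\to0.
\]
The generator $1$ of the first copy of $\Z$ is the class of a minimal projection, and that of the second is $[I]$. All these data are determined by $\chi(Q)$, so $\chi(Q)=\chi(Q')$ implies $\cE_Q\cong\cE_{Q'}$. Conversely, an isomorphism preserves the smallest nonzero ideal $\cK$, and therefore preserves the relation $[p_V]=\chi(Q)[I]$.
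\end{proof}

The definitions of $\cE_Q$, of the Fock representation and of the graph make sense for infinite index sets. No uniformity in the inequalities $|q_{ii}|<1$ is required in the following theorem.

\begin{thm}\label{thm:infinite}
Let $V$ be countably infinite. Then $\cE_Q$ is nuclear and its Fock representation is faithful. If the graph of $Q$ is connected, then $\cE_Q\cong\cO_\infty$.
\end{thm}

\begin{proof}
For finite $J\subseteq V$, let $\cE_J$ be the algebra of the corresponding submatrix. The composition $\cE_J\to\cE_Q\to B(\cF)$ contains the Fock representation of $\cE_J$, so it is isometric by Theorem \ref{thm:faithful}. Hence $\cE_Q$ is the closure of the increasing union of the $\cE_J$, and $\lambda$ is faithful. By Theorem \ref{thm:K}, $\cE_Q$ is nuclear and satisfies the UCT, and $(K_0,[I],K_1)=(\Z,1,0)$.

Suppose that the graph is connected, and let $x\in\cE_Q$ be positive and nonzero. By R{\o}rdam's lemma, some $\cE_J$ contains a nonzero positive element $y\precsim x$. In its own Fock representation, $\cE_J$ contains the compact operators and $p_J$ has rank one, so $p_J\precsim y$. Choose a finite connected set $J'\supsetneq J$ with at least two vertices. Lemma \ref{lem:dominate} gives $I\precsim p_J$ in $\cE_{J'}$. Thus $\cE_Q$ is simple and purely infinite. The Kirchberg--Phillips theorem \cite{Ro} classifies unital UCT Kirchberg algebras by $(K_0,[I],K_1)$, and so $\cE_Q\cong\cO_\infty$.
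\end{proof}

\begin{cor}\label{cor:main}
Let $Q$ be as in \eqref{eq:ccr}.
\begin{enumerate}
\item If $|q_{ij}|<1$ for all $i,j$, then $\cE_Q$ is the Cuntz--Toeplitz algebra on $d$ generators when $|V|=d<\infty$, and is $\cO_\infty$ when $V$ is countably infinite.
\item If $V$ is finite, and $q_{ij}=1$ whenever $i$ and $j$ lie in different components of the graph, then $\cE_Q\cong\cE_{Q^\circ}$.
\end{enumerate}
\end{cor}

\begin{proof}
For $d=1$, the operator $\lambda_1$ is a unilateral shift with positive weights tending to $(1-q_{11})^{-1/2}$, so it generates the Toeplitz algebra, and Theorem \ref{thm:faithful} applies. The remaining cases of (1) follow from Theorems \ref{thm:class} and \ref{thm:infinite}, since the graph is complete and $Q^\circ=0$. In (2), equations \eqref{eq:ccr} and \eqref{eq:commute} show that $\cE_Q$ is the maximal tensor product of the algebras of the components. The same is true of $\cE_{Q^\circ}$, and corresponding factors are isomorphic.
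\end{proof}

\begin{rem}
The hypothesis $|q_{ii}|<1$ cannot be dropped from Theorem \ref{thm:faithful}. For $d=1$ and $q=-1$, the scalar $2^{-1/2}$ solves the relation, whereas $\lambda_1^2=0$. The one case we have not classified, for finite $V$, is that of a disconnected graph with nontrivial phases between its components. Theorems \ref{thm:faithful} and \ref{thm:K} hold there, but the phases do affect the algebra, since noncommutative tori can occur as quotients \cite{Pr}.
\end{rem}

\end{document}
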